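\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[unicode]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def \Db {\mathcal{D}^b}
\def \OO {\mathcal{O}}
\def \GG {\mathcal{G}}
\def \HH {\mathcal{H}}
\def \VV {\mathcal{V}}
\def \C {\mathbb{C}}
\def \P {\mathbb{P}}
\def \Q {\mathbb{Q}}
\def \Z {\mathbb{Z}}
\def \KK {\mathsf{K}}
\def \ge {\geqslant}
\def \le {\leqslant}
\DeclareMathOperator{\Hom}{Hom}

\title{Six-dimensional minifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Galkin, Katzarkov, Mellit and Shinder classified the smooth projective
$n$-folds with a full exceptional collection of length $n+1$ (minifolds)
for $n \le 3$, and for $n=4$ among Fano varieties.
We prove that $\P^6$ is the only minifold of dimension six, and we remove
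the Fano assumption in dimension four.
The main step is to show that a smooth Fano sixfold with the Betti numbers
of $\P^6$ is isomorphic to $\P^6$.
\end{abstract}

\maketitle

\section{Introduction.}

Since the work of Hirzebruch and Kodaira \cite{HK} one has tried to
recognize the complex projective space from as little cohomological
information as possible. It follows from the arguments of Fujita \cite{Fu80}
and Libgober--Wood \cite{LW}, as explained by Debarre \cite{De}, that a Fano
manifold of dimension $n \le 6$ with the \emph{integral cohomology ring} of
$\P^n$ is isomorphic to $\P^n$.

Less is known about \emph{$\Q$-homology projective spaces}, that is, smooth
complex projective varieties with the Betti numbers of $\P^n$. In odd
dimensions these include the quadrics, and in dimensions $2$ and $4$ they
include the fake projective spaces, which are of general type.
The four-dimensional case was studied by Wilson \cite{Wi} and Yeung
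\cite{Ye}.

\medskip

The derived category gives a finer notion. Following Galkin, Katzarkov,
Mellit and Shinder \cite{GKMS}, we say that a smooth complex projective
variety $X$ of dimension $n \ge 1$ is a {\it\bfseries minifold} if $\Db(X)$
has a full exceptional collection of $n+1$ objects. The basic examples are
projective spaces \cite{Be} and odd-dimensional quadrics \cite{Ka}.
Theorem 1.1 of \cite{GKMS} says that the minifolds of dimensions $2$ and $3$
are $\P^2$, $\P^3$, $Q^3$, $V_5$ and the threefolds $V_{22}$, and that a
four-dimensional minifold \emph{which is Fano} is isomorphic to $\P^4$.
This suggests that in even dimensions projective spaces are the only
minifolds. Our main theorem confirms this up to dimension six.

\begin{theorem}\label{mainthm}
1) Every minifold of dimension $4$ is isomorphic to $\P^4$.

2) Every minifold of dimension $6$ is isomorphic to $\P^6$.
\end{theorem}

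Nothing is assumed here about the canonical class, and the exceptional
objects may be arbitrary complexes. We do not settle dimension five, or the
even dimensions $n \ge 8$.

\medskip

In Section 2 we reduce to the case of Fano varieties (Proposition
\ref{prop-fano}). Bondal--Polishchuk \cite{BP} and Positselski \cite{Po}
showed that a minifold is Fano if the collection consists of sheaves or is
strong. The general case is listed as an open question by Loginov and Orlov
\cite[Section 2]{LO}; we need it, and we give a proof.
Its starting point is that a product of $n$ self-extensions of a point is
non-zero, which is also what underlies Rouquier's lower bound for the
dimension of $\Db(X)$ \cite{Ro}. We compare this product with
Harder--Narasimhan filtrations.

In Section 3 we treat dimension six. Once the variety is known to be Fano,
it turns out that the Betti numbers suffice.

\begin{theorem}\label{theorem-six}
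A smooth complex Fano variety with the Betti numbers of $\P^6$ is isomorphic
to $\P^6$.
\end{theorem}

The proof begins with the relations between Chern numbers found by Libgober
and Wood. In \cite{LW,De} the hypothesis on the integral cohomology ring
leaves only a few values of the degree $c_1^6$, and each is excluded by
divisibility arguments. In our situation the degree is unknown.
We derive an equation between $c_1^6$, $c_1^4c_2$ and $h^0(-K_X)$
(Proposition \ref{prop-equation}) and study it at the primes $2$ and $3$.
Its solutions are bounded by means of Hwang's semistability theorem
\cite{Hw} and an estimate of Lyu and Zhang \cite{LZ}.
The remaining cases are few enough to check by hand, and the Appendix
contains a table of them.

\section{Minifolds}

We work over $\C$. Tensor products and pullbacks of objects of the bounded
derived category of coherent sheaves are derived.
Recall that objects $E_0, \dots, E_n$ of $\Db(X)$ form a \emph{full
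exceptional collection} if $\Hom^*(E_i,E_i) = \C$, $\Hom^*(E_j,E_i) = 0$ for
$j > i$, and they generate $\Db(X)$ as a triangulated category.
We use the following facts.

\begin{lemma}[{\cite[Proposition 2.1, Lemma 2.5]{GKMS}}]\label{lemma-basic}
A minifold $X$ is a $\Q$-homology projective space, and one of the line
bundles $\omega_X$, $\omega_X^{-1}$ is ample.
\end{lemma}

The goal of this section is to rule out the case of ample $\omega_X$.

\begin{proposition}\label{prop-fano}
Every minifold is a Fano variety.
\end{proposition}

We first attach a filtered vector space to each object of $\Db(X)$.
Fix an ample divisor on $X$, let $\mu$ be the corresponding slope, and let
$\KK = \C(X)$. For a coherent sheaf $\GG$ and $s \in \Q$, let
$\GG^{\ge s} \subset \GG$ be the preimage of the largest term of the
Harder--Narasimhan filtration of $\GG/\mathrm{torsion}$ whose factors all
have slope $\ge s$. For $E \in \Db(X)$ we denote by
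\[
\Phi(E) \supset \Phi(E)^{\ge s}
\]
the stalks of $\bigoplus_j \HH^j(E)$ and $\bigoplus_j \HH^j(E)^{\ge s}$ at
the generic point of $X$. Thus $\Phi(E)$ is a finite-dimensional graded
vector space over $\KK$ with a decreasing filtration by graded subspaces.
We call a linear map \emph{filtered} if for every $s$ it sends the step
$\ge s$ into the step $\ge s$.

\begin{lemma}\label{lemma-slopes}
(1) A morphism $E \to F[k]$ induces a filtered map $\Phi(E) \to \Phi(F)$.

(2) The K\"unneth isomorphism identifies $\Phi(E \otimes F)^{\ge s}$ with
\[
\sum_{u+v \ge s} \Phi(E)^{\ge u} \otimes_\KK \Phi(F)^{\ge v}.
\]
\end{lemma}
\begin{proof}
(1) is the functoriality of the Harder--Narasimhan filtration.

For (2), note that the filtration on the generic stalk of a sheaf depends
only on its torsion-free quotient outside a closed subset of codimension
two. Over a discrete valuation ring the natural map
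\[
\bigoplus_{i+j=k} \HH^i(E) \otimes \HH^j(F) \to \HH^k(E \otimes F)
\]
is a split injection with torsion cokernel. Hence it is an isomorphism on
torsion-free quotients outside codimension two. The claim now follows
because in characteristic zero the tensor product of semistable sheaves of
slopes $u$ and $v$ is, modulo torsion, semistable of slope $u+v$
\cite[Theorem 3.1.4]{HL}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-fano}]
By Lemma \ref{lemma-basic} it is enough to prove that $\mu(\omega_X) \le 0$.
The filtration of $\Phi(L)$ for a line bundle $L$ has a single jump, at
$\mu(L)$. So it is enough to construct a non-zero filtered map
$\Phi(\omega_X) \to \Phi(\OO_X)$.

Let $E_0, \dots, E_n$ be a full exceptional collection. The subcategories
$E_i \boxtimes \Db(X)$ form a semi-orthogonal decomposition of
$\Db(X \times X)$ (see \cite{Ku}). Decomposing the structure sheaf of the
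diagonal, we get objects $F_i \in \Db(X)$ and exact triangles
\begin{equation}\label{tower}
G_{i+1} \to G_i \to E_i \boxtimes F_i \to G_{i+1}[1],
\qquad G_0 = \OO_\Delta, \quad G_{n+1} = 0.
\end{equation}
For $i<n$ let $\delta_i$ be the composition
\[
E_i \boxtimes F_i \to G_{i+1}[1] \to E_{i+1} \boxtimes F_{i+1}[1].
\]

\medskip

We localize these triangles at the generic point of the diagonal. The local
ring $R$ of $X \times X$ at this point is a localization of
$\KK \otimes_\C \KK$, and its residue field is $\KK$. The stalk of
$E_i \boxtimes F_i$ is isomorphic to the graded free module
\[
P_i = \bigl(\Phi(E_i) \otimes_\C \Phi(F_i)\bigr)
      \otimes_{\KK \otimes_\C \KK} R
\]
with zero differential. We give $P_i$ the product filtration.
By Lemma \ref{lemma-slopes}(2),
\begin{equation}\label{fibre}
P_i \otimes_R \KK = \Phi(E_i \otimes F_i)
\end{equation}
as filtered vector spaces. Choose homogeneous bases of $\Phi(E_i)$ and
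$\Phi(F_i)$ adapted to the filtrations. Their products form a basis of
$P_i$ such that each $P_i^{\ge s}$ is spanned by a subset of it.

By the K\"unneth formula, $\delta_i$ is a sum of exterior products of
morphisms $E_i \to E_{i+1}[k]$ and $F_i \to F_{i+1}[1-k]$. Therefore the map
$d_i \colon P_i \to P_{i+1}$ which it induces on cohomology is filtered,
by Lemma \ref{lemma-slopes}(1).

Since $P_i$ is free, every morphism from $P_i$ in the derived category of
$R$-modules is represented by a map of complexes. Taking cones in
(\ref{tower}) for $i = n, \dots, 0$, we represent the stalk $\KK$ of
$\OO_\Delta$ by a complex
\[
C = (P_0 \oplus \dots \oplus P_n,\ d), \qquad
d(P_i) \subset \bigoplus_{j>i} P_j,
\]
in which the component $P_i \to P_{i+1}$ of $d$ is $\pm d_i$.
The projection $C \to P_0$ represents $\OO_\Delta \to E_0 \boxtimes F_0$,
and the inclusion $P_n \to C$ represents
$E_n \boxtimes F_n = G_n \to \OO_\Delta$.
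As $\HH^{-p}(\Delta^* \OO_\Delta) = \Omega^p_X$, we have
\[
H^{-n}(C \otimes_R \KK) = \Phi(\omega_X), \qquad
H^{0}(C \otimes_R \KK) = \Phi(\OO_X).
\]

\medskip

Next we construct an isomorphism between these two lines. Let
$x_1, \dots, x_n$ be a transcendence basis of $\KK$. The elements
$z_j = x_j \otimes 1 - 1 \otimes x_j$ form a regular system of parameters of
$R$, and the derivations $\partial_j = (\partial/\partial x_j) \otimes 1$ of
$R$ satisfy $\partial_j z_j = 1$ and $\partial_j z_l = 0$ for $l \ne j$.
For a map $f$ of free modules with chosen bases, let $\partial_j f$ be the
$R$-linear map obtained by differentiating the entries of its matrix.

Differentiating $d^2=0$ shows that $\partial_j d$ anticommutes with $d$, so
it acts on $H^*(C \otimes_R \KK)$. This action does not depend on the choice
of the free complex. Indeed, a map of complexes
$\varphi \colon (C,d) \to (C',d')$ satisfies
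\[
\varphi \, (\partial_j d) - (\partial_j d') \, \varphi
 = d' \, (\partial_j \varphi) - (\partial_j \varphi) \, d,
\]
and the right hand side sends cycles of $C \otimes_R \KK$ to boundaries.
Our complex $C$ is homotopy equivalent to the Koszul complex of
$z_1, \dots, z_n$. Its differential is $d' = \sum z_j \iota_j$, where the
$\iota_j$ are the contractions on $\Lambda^* R^n$, and so
$\partial_j d' = \iota_j$. It follows that
\[
\Theta = (\partial_n d) \cdots (\partial_1 d)
\]
induces an isomorphism $H^{-n}(C \otimes_R \KK) \to H^0(C \otimes_R \KK)$.

\medskip

Now we use the length of the collection. Each $\partial_j d$ sends $P_i$
into $\bigoplus_{l>i} P_l$. Hence $\Theta$ has only one non-zero component,
namely
\[
\theta = \pm (\partial_n d_{n-1}) \cdots (\partial_1 d_0)
\colon P_0 \to P_n.
\]
In our bases a map is filtered if and only if certain entries of its matrix
vanish, and this property is preserved by differentiation. So $\theta$ is
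filtered. By (\ref{fibre}), the isomorphism induced by $\Theta$ factors as
\[
\Phi(\omega_X) \to \Phi(E_0 \otimes F_0) \xrightarrow{\ \theta\ }
\Phi(E_n \otimes F_n) \to \Phi(\OO_X).
\]
The outer arrows are induced by the morphisms
$\Delta^*\OO_\Delta \to E_0 \otimes F_0$ and
$E_n \otimes F_n \to \Delta^*\OO_\Delta$ in $\Db(X)$, so they are filtered by
Lemma \ref{lemma-slopes}(1). This is the required non-zero filtered map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
By Lemma \ref{lemma-basic} and Proposition \ref{prop-fano}, a minifold is a
Fano $\Q$-homology projective space. In dimension four we apply
\cite[Theorem 1.1(3)]{GKMS}, by which a Fano minifold is $\P^4$.
In dimension six we apply Theorem \ref{theorem-six}, which is proved in the
next section.
\end{proof}

\section{Fano sixfolds with the Betti numbers of projective space}

We start with a bound which is valid in any dimension. The inequality and
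its proof by a jet filtration are due to Lyu and Zhang \cite{LZ}. The earlier
bound $c_1^n \le (2n)^n$ under the same hypothesis appears in \cite{Ra}.
We include the short argument, together with the case of equality.

\begin{lemma}\label{lemma-jets}
Let $X$ be a smooth Fano $n$-fold whose tangent bundle is slope semistable
with respect to $-K_X$. Then for all $k \ge 1$
\[
h^0(X,-kK_X) \le \binom{(n+1)k+n}{n},
\]
and in particular $c_1^n \le (n+1)^n$. If equality holds for some $k$, then
$X \cong \P^n$.
\end{lemma}
\begin{proof}
Put $L = \omega_X^{-k}$, $V = H^0(X,L)$ and $M = (n+1)k$. Let $\VV_m$ be the
kernel of the map $V \otimes \OO_X \to J^m L$ to the bundle of $m$-jets, and
let $\VV_{-1} = V \otimes \OO_X$. Then $\VV_m = 0$ for $m \gg 0$, and
$\VV_{m-1}/\VV_m$ is a subsheaf of $S^m\Omega^1_X \otimes L$. Denote its rank
by $r_m$, so that $\sum r_m = \dim V$.

The bundle $S^m\Omega^1_X \otimes L$ is semistable of slope
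$(k - m/n)\,c_1^n$, and the degrees of the sheaves $\VV_{m-1}/\VV_m$ add up
to zero. Therefore
\[
\sum_m r_m (m - nk) \le 0.
\]
Let $\rho_m = \binom{m+n-1}{n-1}$ for $0 \le m \le M$, and $\rho_m = 0$ for
$m > M$. Then $\sum \rho_m = \binom{M+n}{n}$ and
$\sum m\rho_m = n\binom{M+n}{n+1}$, which gives $\sum \rho_m(m-nk) = 0$.
Subtracting, and writing $m - nk = k + (m-M)$, we obtain
\[
k \left( \dim V - \binom{M+n}{n} \right)
 + \sum_m (r_m - \rho_m)(m-M) \le 0.
\]
All terms of the last sum are non-negative, because $r_m \le \rho_m$ for
$m \le M$. This proves the inequality, and letting $k \to \infty$ gives the
bound on $c_1^n$.

In the case of equality $r_m = 0$ for $m > M$. So
$V \otimes \OO_X \to J^M L$ is an injective map of vector bundles of the same
rank. Both have degree zero, since $\sum \rho_m(m-nk) = 0$, and hence the map
is an isomorphism. Then $S^M\Omega^1_X \otimes L$ is a subbundle of a trivial
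bundle, so that $S^M T_X$ is a quotient of $V^\vee \otimes L$. Thus $T_X$ is
ample, and $X \cong \P^n$ by Mori's theorem \cite{Mo}.
\end{proof}

\medskip

From now on $X$ is a smooth Fano sixfold with the Betti numbers of $\P^6$.
Its Hodge numbers are then those of $\P^6$ as well. We take cohomology modulo
torsion. By Poincar\'e duality $H^6(X,\Z)$ is a unimodular lattice of rank
one. Since $c_1^6 > 0$, it has a generator $g$ such that $g^2 = 1$ and
\[
c_1^3 = \beta g, \qquad c_1c_2 = \gamma g, \qquad c_3 = y g
\]
with $\beta, \gamma, y \in \Z$ and $\beta > 0$. As $b_4(X) = 1$, in rational
cohomology we have
\[
c_2 = t\,c_1^2, \qquad t = \gamma/\beta.
\]
We also put
\[
\kappa = c_2^3 = t^3\beta^2, \qquad
D = c_1^3c_3 - c_1^2c_4, \qquad
N = h^0(X,-K_X) - 1.
\]
These three numbers are integers, and so is $tD = c_1c_2c_3 - c_2c_4$.
Note that $\beta\kappa = \gamma^3$.
For $\P^6$ one has $\beta = 343$, $t = 3/7$ and $N = 1715$.

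\begin{proposition}\label{prop-equation}
Let $q(t) = 4t^3 + 19t^2 + 24t + 6$. Then
\begin{equation}\label{main-eq}
96\,(8+15t)\,N = 11907 + q(t)\,\beta^2.
\end{equation}
Moreover, the integer $(3+t)\beta^2 = \beta(3\beta+\gamma)$ is divisible by
$12$.
\end{proposition}
\begin{proof}
The Riemann--Roch theorem and the equalities $\chi(\Omega_X^p) = (-1)^p$ give
$c_6 = 7$, $c_1c_5 = 147$, and the two relations of Libgober and Wood
(\cite[p.~150]{LW}, see also \cite[Section 7]{De}):
\begin{gather*}
-c_1^3c_3 + 3c_1c_2c_3 + c_1^2c_4 - 3c_3^2 + 3c_2c_4 = 3675, \\
\begin{aligned}
2c_1^6 - 12c_1^4c_2 + 11c_1^2c_2^2 + 10c_2^3 + 5c_1^3c_3 + 11c_1c_2c_3
 \qquad & \\
 {} - c_3^2 - 5c_1^2c_4 - 9c_2c_4 &= 60760.
\end{aligned}
\end{gather*}
As identities between Chern numbers, they depend only on the Hodge numbers
of $X$. Substituting $c_1^2c_4 = \beta y - D$ and
$c_2c_4 = \gamma y - tD$, we get
\begin{align}
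3y(2\gamma - y) - (1+3t)D &= 3675, \label{eqA} \\
y(2\gamma - y) + (5+9t)D + f &= 60760, \label{eqB}
\end{align}
where
\[
f = 10\kappa + 11\gamma^2 - 12\beta\gamma + 2\beta^2
  = (10t^3 + 11t^2 - 12t + 2)\beta^2.
\]
Subtracting (\ref{eqA}) from three times (\ref{eqB}) eliminates $y$:
\begin{equation}\label{eqC}
(16+30t)D + 3f = 178605.
\end{equation}

Now we bring in the Hilbert polynomial. With $m = k(k+1)$, the Riemann--Roch
theorem reads
\[
\chi(-kK_X) = 1 + \frac{(3t^2-t)\beta^2 + D}{1440}\,m
 + \frac{(5t-1)\beta^2}{1440}\,m^2 + \frac{\beta^2}{720}\,m^3.
\]
By Kodaira vanishing $\chi(-K_X) = N+1$, so the case $k=1$ gives
\[
D = 720N - 3(t+1)(t+2)\beta^2.
\]
We substitute this into (\ref{eqC}) and use the identity
\[
(16+30t)(t+1)(t+2) - (10t^3+11t^2-12t+2) = 5q(t).
\]
After division by $15$ we obtain (\ref{main-eq}). The case $k=2$ gives
\[
\chi(-2K_X) = 1 + 3N + \frac{(3+t)\beta^2}{12},
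\]
which proves the last claim.
\end{proof}

Let $a$ be the largest integer such that $a^3$ divides $\beta^2$. Since
$t^3\beta^2 = \kappa$ is an integer, we can write
\[
t = x/a, \qquad x \in \Z.
\]

\begin{lemma}\label{lemma-congruences}
(1) $\beta$ is odd, and $x \equiv a\,(\beta^2-7)/2 \pmod{16}$.

(2) If $3 \nmid \beta$, then $3 \mid x$.

(3) If $3 \mid \beta$, then $3 \nmid x$, and the exponent of $3$ in $\beta$
is a multiple of $3$.
\end{lemma}
\begin{proof}
(1) Since $D$ and $tD$ are integers, (\ref{eqC}) shows that $f$ is odd. So
$\gamma$ is odd, and $\beta\kappa = \gamma^3$ implies that $\beta$ is odd.
Hence $t$ is a $2$-adic unit, and we compute in $\Z_2$.

As $4$ divides $(3+t)\beta^2$, we have $t = 1+4s$ with $s \in \Z_2$. Then
\[
q(t) = 53 + 296s + 496s^2 + 256s^3 \equiv 21 - 8s \pmod{32}.
\]
Write $\beta^2 = 1+8e$. Reducing (\ref{main-eq}) modulo $32$, we find
\[
0 \equiv 3 + (21-8s)(1+8e) \equiv 24 + 8(e-s) \pmod{32}.
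\]
Thus $s \equiv e-1 \pmod 4$, and
$t \equiv 4e-3 = (\beta^2-7)/2 \pmod{16}$.

(2) Since $3$ divides $\beta(3\beta+\gamma)$, it divides $\gamma$. Hence it
divides $x = a\gamma/\beta$.

(3) Here $3 \mid \gamma$ because $\beta\kappa = \gamma^3$, and so
$f \equiv \kappa \pmod 3$. By (\ref{eqA}) we have $3 \mid D$. Then
(\ref{eqB}) gives $\kappa \equiv 1 + y^2 \pmod 3$, so that $3 \nmid \kappa$.
Both claims follow from $\kappa = x^3 \cdot (\beta^2/a^3)$ and
$\beta\kappa = \gamma^3$.
\end{proof}

\begin{lemma}\label{lemma-bounds}
(1) $\beta \le 343$ and $N \le 1715$. If $N = 1715$, then $X \cong \P^6$.

(2) $5/12 \le t \le \max(1,\ 811/\beta - 2)$.

(3) $t < 46$. If $\beta \ge 5$ then $t < 20$, and if $\beta \ge 25$ then
$t < 18$.
\end{lemma}
\begin{proof}
Hwang \cite{Hw} proved that the tangent bundle of a smooth Fano sixfold of
Picard number one is slope semistable. So (1) follows from Lemma
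\ref{lemma-jets}, since $c_1^6 = \beta^2$ and $\binom{13}{6} = 1716$.
Bogomolov's inequality for $T_X$ \cite[Theorem 7.3.1]{HL} says that
$(12c_2 - 5c_1^2)\,c_1^4 \ge 0$, that is, $t \ge 5/12$.

For the upper bounds we may assume that $t \ge 1$. Then
\[
4q(t) - (8+15t)(t+2)^2 = t^3 + 8t^2 + 4t - 8 > 0,
\]
and (\ref{main-eq}) gives
\begin{equation}\label{lowerN}
\beta^2(t+2)^2 < 384N.
\end{equation}
The number $\beta(t+2)$ is an integer and $384 \cdot 1715 < 812^2$. This
proves (2).

An ample line bundle $L$ on an $n$-dimensional projective variety satisfies
$h^0(L) \le L^n + n$; this is the non-negativity of Fujita's $\Delta$-genus
\cite[(4.2)]{Fu90}. Hence $N \le \beta^2+5$, and (\ref{lowerN}) gives
$(t+2)^2 < 384\,(1 + 5/\beta^2)$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem-six}]
By Lemmas \ref{lemma-congruences} and \ref{lemma-bounds}, $\beta$ is odd,
$\beta \le 343$, and the exponent of $3$ in $\beta$ is $0$ or $3$.

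Suppose first that $\beta$ is square-free. Then $a = 1$ and $3 \nmid \beta$,
so $t = x$ is a positive integer. By Lemma \ref{lemma-congruences} it is
divisible by $3$ and congruent to $1$ modulo $4$, that is,
$t \equiv 9 \pmod{12}$.

If $\beta = 1$, then in addition $t \equiv 13 \pmod{16}$ and $t < 46$. So
$t = 45$, and (\ref{main-eq}) gives $N = 4333/683$, which is not an integer.

If $\beta \ge 5$, then $t < 20$. So $t = 9$, and $\beta \le 73$ by Lemma
\ref{lemma-bounds}(2). By (\ref{main-eq}), $143$ divides
$11907 + 4677\beta^2$. This means that $\beta \equiv \pm 5 \pmod{11}$ and
$\beta \equiv \pm 2 \pmod{13}$, so $\beta$ is congruent to $28$, $50$, $93$
or $115$ modulo $143$. No odd number between $1$ and $73$ has this property.

\medskip

Therefore $\beta$ is not square-free, and it is one of the fifteen numbers
\begin{gather*}
25,\ 27,\ 49,\ 121,\ 125,\ 135,\ 169,\ 175, \\
189,\ 245,\ 275,\ 289,\ 297,\ 325,\ 343.
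\end{gather*}
For each of them, Lemma \ref{lemma-bounds} confines $x$ to an interval, and
Lemma \ref{lemma-congruences} prescribes $x$ modulo $16$ and whether $3$
divides $x$. The table in the Appendix lists all such $x$, together with the
value of $N$ given by (\ref{main-eq}). The only case in which $N$ is an
integer is $\beta = 343$, $x = 21$. There $N = 1715$, and so
$X \cong \P^6$ by Lemma \ref{lemma-bounds}(1).
\end{proof}

\section*{Appendix: table of numerical candidates}

The third column gives the residue $a(\beta^2-7)/2$ of $x$ modulo $16$. The
fourth gives the range of integers $x$ allowed by parts (2) and (3) of Lemma
\ref{lemma-bounds}. The fifth lists all $x$ in this range which have the
required residue and for which exactly one of $x$, $\beta$ is divisible by
$3$. The last column is
\[
N = \frac{11907 + q(x/a)\,\beta^2}{96\,(8 + 15x/a)}.
\]

\begin{center}
\small
\begin{tabular}{|c|c|c|c||c|c|}
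\hline
$\beta$ & $a$ & $x \bmod 16$ & range of $x$ & $x$ & $N$ \\
\hline
\hline
$25$  & $5$  & $9$  & $[3,89]$   & $9$   & $997/35$ \\
      &      &      &            & $57$  & $56602/179$ \\
\hline
$27$  & $9$  & $1$  & $[4,161]$  & $17$  & $3700/109$ \\
      &      &      &            & $49$  & $31022/269$ \\
      &      &      &            & $65$  & $61363/349$ \\
      &      &      &            & $97$  & $170765/509$ \\
      &      &      &            & $113$ & $255970/589$ \\
      &      &      &            & $145$ & $502748/749$ \\
      &      &      &            & $161$ & $670465/829$ \\
\hline
$49$  & $7$  & $11$ & $[3,101]$  & $27$  & $107800/461$ \\
      &      &      &            & $75$  & $1290121/1181$ \\
\hline
$121$ & $11$ & $7$  & $[5,51]$   & $39$  & $853919/673$ \\
\hline
$125$ & $25$ & $9$  & $[11,112]$ & $57$  & $168995/211$ \\
      &      &      &            & $105$ & $120292/71$ \\
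\hline
$135$ & $9$  & $13$ & $[4,36]$   & $13$  & $52976/89$ \\
      &      &      &            & $29$  & $236401/169$ \\
\hline
$169$ & $13$ & $1$  & $[6,36]$   & $33$  & $987025/599$ \\
\hline
$175$ & $5$  & $1$  & $[3,13]$   & none  & \\
\hline
$189$ & $9$  & $9$  & $[4,20]$   & none  & \\
\hline
$245$ & $7$  & $15$ & $[3,9]$    & none  & \\
\hline
$275$ & $5$  & $5$  & $[3,5]$    & none  & \\
\hline
$289$ & $17$ & $13$ & $[8,17]$   & none  & \\
\hline
$297$ & $9$  & $13$ & $[4,9]$    & none  & \\
\hline
$325$ & $5$  & $13$ & $[3,5]$    & none  & \\
\hline
$343$ & $49$ & $5$  & $[21,49]$  & $21$  & $1715$ \\
\hline
\end{tabular}
\end{center}

\begin{thebibliography}{GKMS}

\bibitem[Be]{Be} A.~Beilinson,
\emph{Coherent sheaves on $\P^n$ and problems of linear algebra},
Funct. Anal. Appl. 12 (1978), 214--216.

\bibitem[BP]{BP} A.~Bondal, A.~Polishchuk,
\emph{Homological properties of associative algebras: the method of helices},
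Russian Acad. Sci. Izv. Math. 42 (1994), 219--260.

\bibitem[De]{De} O.~Debarre,
\emph{Cohomological characterizations of the complex projective space},
arXiv:1512.04321.

\bibitem[Fu80]{Fu80} T.~Fujita,
\emph{On topological characterizations of complex projective spaces and
affine linear spaces}, Proc. Japan Acad. Ser. A 56 (1980), 231--234.

\bibitem[Fu90]{Fu90} T.~Fujita,
\emph{Classification theories of polarized varieties},
London Math. Soc. Lecture Note Ser. 155, Cambridge University Press, 1990.

\bibitem[GKMS]{GKMS} S.~Galkin, L.~Katzarkov, A.~Mellit, E.~Shinder,
\emph{Minifolds and phantoms}, arXiv:1305.4549.

\bibitem[HK]{HK} F.~Hirzebruch, K.~Kodaira,
\emph{On the complex projective spaces},
J. Math. Pures Appl. 36 (1957), 201--216.

\bibitem[HL]{HL} D.~Huybrechts, M.~Lehn,
\emph{The geometry of moduli spaces of sheaves}, 2nd ed.,
Cambridge University Press, 2010.

\bibitem[Hw]{Hw} J.-M.~Hwang,
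\emph{Stability of tangent bundles of low dimensional Fano manifolds with
Picard number 1}, Math. Ann. 312 (1998), 599--606.

\bibitem[Ka]{Ka} M.~Kapranov,
\emph{On the derived categories of coherent sheaves on some homogeneous
spaces}, Invent. Math. 92 (1988), 479--508.

\bibitem[Ku]{Ku} A.~Kuznetsov,
\emph{Base change for semiorthogonal decompositions},
Compos. Math. 147 (2011), 852--876.

\bibitem[LW]{LW} A.~Libgober, J.~Wood,
\emph{Uniqueness of the complex structure on K\"ahler manifolds of certain
homotopy types}, J. Differential Geom. 32 (1990), 139--154.

\bibitem[LO]{LO} K.~Loginov, D.~Orlov,
\emph{Non-commutative Fano varieties and three-dimensional minifolds},
arXiv:2609.39766.

\bibitem[LZ]{LZ} K.~Lyu, K.~Zhang,
\emph{Quantized volume comparison for Fano manifolds, II}, arXiv:2608.17397.

\bibitem[Mo]{Mo} S.~Mori,
\emph{Projective manifolds with ample tangent bundles},
Ann. of Math. 110 (1979), 593--606.

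\bibitem[Po]{Po} L.~Positselski,
\emph{All strictly exceptional collections in $\Db_{coh}(\P^m)$ consist of
vector bundles}, arXiv:alg-geom/9507014.

\bibitem[Ra]{Ra} Z.~Ran,
\emph{On semipositivity of sheaves of differential operators and the degree
of a unipolar $\Q$-Fano variety}, arXiv:math/9811022.

\bibitem[Ro]{Ro} R.~Rouquier,
\emph{Dimensions of triangulated categories}, J. K-Theory 1 (2008), 193--256.

\bibitem[Wi]{Wi} P.~M.~H.~Wilson,
\emph{On projective manifolds with the same rational cohomology as $\P^4$},
Rend. Sem. Mat. Univ. Politec. Torino, special issue (1986), 15--23.

\bibitem[Ye]{Ye} S.-K.~Yeung,
\emph{Uniformization of fake projective four spaces},
Acta Math. Vietnam. 35 (2010), 199--205.

\end{thebibliography}

\end{document}
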